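\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\Rae}{\R_{\mathrm{an},\exp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rkan}{\operatorname{rk}_{\mathrm{an}}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\claim}[2]{\medskip\noindent{\it Claim #1}\/: {\it #2}\medskip}

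\begin{document}

\title{Exponentially Bounded O-minimal Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Pfaffian closure of an exponentially bounded o-minimal expansion of the real field need not be exponentially bounded. Our example is even levelled, and one integration suffices. We also construct exponentially bounded o-minimal structures that are not levelled.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\noindent
By Speissegger \cite{S}, every o-minimal expansion $\cS$ of the real field has an o-minimal expansion $\cP(\cS)$, its {\em Pfaffian closure}, in which the antiderivatives of continuous definable functions on intervals are again definable. Lion, Miller, and Speissegger \cite{LMS} proved that if $\cS$ is polynomially bounded, then $\cP(\cS)$ is {\em exponentially bounded\/}: each definable function $\R\to\R$ eventually lies below some iterate $\exp_n$ of $\exp$. This leaves open whether it is enough that $\cS$ be exponentially bounded.

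The question also makes sense under a stronger hypothesis. Following \cite{Ros,MM}, call $\cS$ {\em levelled\/} if for each definable $f\colon\R\to\R$ tending to $+\infty$ there are $m$, $n$ with $\log_m f(x)/\log_n x\to1$ as $x\to+\infty$. Levelled structures are exponentially bounded, and $\Rae$ is levelled \cite{MM}. In both forms the answer is negative:

\begin{thmx}\label{thmA}
There is an analytic function $\gamma\colon\R\to\R^{>}$ such that $(\Rae,\gamma)$ is o-minimal and levelled, while the antiderivatives of $\gamma$ tend to $+\infty$ more slowly than every $\log_n$. Hence the Pfaffian closure of this structure is not exponentially bounded.
\end{thmx}

\noindent
Miller and Speissegger \cite{MS} showed that the growth of Pfaffian chains over an o-minimal structure depends on whether it is closed under asymptotic integration. To our knowledge, no o-minimal expansion of the real exponential field was known to lack this property. Ours lacks it, and its Hardy field does not embed into the field $\T$ of transseries; see Corollary~\ref{cor:gap}.

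By an {\em Abel function\/} we mean an analytic $A\colon\R\to\R$ with $A'>0$ and $A(e^x)=A(x)+1$ for all $x$. Kneser \cite{Kn} proved that there is one. We can take $\gamma=A'$ for any such $A$. For real $t\ge0$ we also have the analytic function $\exp_t\colon\R\to\R$ given by $A(\exp_t x)=A(x)+t$. For a group $G$ with $\Z\subseteq G\subseteq\R$, let
$$\cS_G\ :=\ \big(\Rae,\ A',\ (\exp_t)_{t\in G,\,t>0}\big).$$

\begin{thmx}\label{thmB}
The structure $\cS_G$ is o-minimal. If $f\colon\R\to\R$ is definable in $\cS_G$ and tends to $+\infty$, then $A(f(x))-A(x)$ tends to an element of $G$ as $x\to+\infty$.
\end{thmx}

\noindent
So every $\cS_G$ is exponentially bounded, and for $G\ne\Z$ it is not levelled. This settles whether exponentially bounded o-minimal structures must be levelled; cf.~\cite{MM}.

\medskip\noindent
It is well known that integrating a germ like $1/(x\log x\log_2x\cdots)$ leads out of the exponential scale; see \cite{ADHgaps} for this phenomenon in $H$-fields. The difficulty is to place such a germ in an o-minimal structure without already leaving that scale. Boshernitzan \cite{Bos} put transexponential germs in Hardy fields, Padgett \cite{Pad} built such a Hardy field closed under composition, and Fu \cite{Fu} gave a conditional approach to o-minimality. Any example as in Theorem~\ref{thmA} yields a transexponential o-minimal structure, in our case $(\Rae,A)$. Our concern is the upper bound on growth in its reducts $\cS_G$, which the o-minimality of $(\Rae,A)$ does not by itself provide.

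Our main device resembles one used by Aschenbrenner and van den Dries \cite[Lemma~2.3, Proposition~4.1]{AD}. They replace a germ by an approximant whose derivatives are so close to the original ones that the elements obtained by repeated logarithmic differentiation keep their valuations. Their approximant comes from Whitney's theorem, and what they gain is analyticity. Ours is a Hermite interpolation polynomial, and what we gain is that its coefficients lie in a prescribed field. In this way the derivatives of $A$ at several nearby points produce many independent valuations (Section~\ref{sec:jets}).

Section~\ref{sec:rank} turns this into a rank inequality, by the method of counting valuations along a chain of exponentials from Wilkie \cite{W96}. Section~\ref{sec:zeros} derives o-minimality from it, using \cite{Lion,W99}. The inequality is sharp enough to be used with parameters, and this gives the growth bounds in Section~\ref{sec:proofs}.

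\subsection*{Notations and conventions}
The letters $i,j,k,m,n,r$ denote elements of $\N=\{0,1,2,\dots\}$. ``Definable'' allows real parameters. We fix $A$ and $G$ as above and set $\gamma:=A'$, $\cR:=\Rae$.

We also fix a $\mathfrak c^+$-saturated elementary extension $\R^*$ of $(\cR,A)$, where $\mathfrak c=2^{\aleph_0}$. Sets and functions definable in $(\cR,A)$ keep their names when extended to $\R^*$. For $y,z\in\R^*$ we write $y\preceq z$ if $|y|\le C|z|$ for some real $C$, and $y\prec z$ if $z\not\preceq y$. We write $y\asymp z$ if $y\preceq z\preceq y$. We call $y$ {\em finite\/} if $y\preceq1$ and {\em large\/} if $y>\R$. Let $v$ be the valuation on $\R^*$ whose ring consists of the finite elements.

An {\em $\cR$-subfield\/} is a subfield $E\supseteq\R$ of $\R^*$ closed under all $\cR$-definable functions. Its rank $\rk E$ is its dimension over $\R$ with respect to definable closure in $\cR$. In the same way we define $\Ran$-subfields $F$ and $\rkan F$. All these fields are real closed. We use two facts:
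\begin{enumerate}
\item[(F1)] the $\cR$-subfield generated by a set is the smallest $\Ran$-subfield that contains this set and is closed under $\exp$ and $\log$ \cite[Corollary~4.7]{DMM};
\item[(F2)] if $\rkan F<\infty$, then $\dim_{\Q}v(F^\times)\le\rkan F$. This is the Wilkie inequality; see \cite{W96} and \cite[Section~5]{vdD}.
\end{enumerate}

\section{Abel Functions}

\noindent
Here we collect what we need about $A$. Put $\theta:=x\frac{d}{dx}$. There are integers $\sigma_{ik}$, $\tau_{ki}$ (Stirling numbers), with $\tau_{k0}=(-1)^kk!$, such that
$$\theta^{i+1}=\sum_{k\le i}\sigma_{ik}\,x^{k+1}\frac{d^{k+1}}{dx^{k+1}},\qquad
x^{k+1}\frac{d^{k+1}}{dx^{k+1}}=\theta(\theta-1)\cdots(\theta-k)=\sum_{i\le k}\tau_{ki}\,\theta^{i+1}.$$
Applying these operators to $A(x)=A(\log x)+1$ gives for $x>0$:
\begin{align}
\gamma^{(i)}(\log x)\ &=\ \sum_{k\le i}\sigma_{ik}\,x^{k+1}\gamma^{(k)}(x),\label{eq:down}\\
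x^{k+1}\gamma^{(k)}(x)\ &=\ \sum_{i\le k}\tau_{ki}\,\gamma^{(i)}(\log x).\label{eq:up}
\end{align}
In particular $\gamma(\log x)=x\gamma(x)$. Applying $\theta^{i+1}$ to $\log x$ and to $1/x$ shows that the polynomial $b_i(T):=\sum_{k\le i}(-1)^kk!\,\sigma_{ik}T^{k+1}$ satisfies
\begin{equation}\label{eq:simple}
b_i'(1)=(-1)^i,\qquad b_i(1)=0\qquad(i\ge1).
\end{equation}

\begin{lemma}\label{lem:est}
As $x\to+\infty$ we have $x^k\gamma^{(k)}(x)/\gamma(x)\to(-1)^kk!$. Consequently $\log\gamma(x)/\log x\to-1$, and $\gamma(x+s)/\gamma(x)\to1$ uniformly for $|s|\le1$.
\end{lemma}
\begin{proof}
Set $u_k(x):=x^k\gamma^{(k)}(x)/\gamma(x)$. By \eqref{eq:up}, for $y>0$,
$$u_k(e^y)\ =\ (-1)^kk!+\sum_{1\le i\le k}\tau_{ki}\,y^{-i}u_i(y).$$
So $U:=\max_{i\le k}|u_i|$ satisfies $U(e^y)\le k!+U(y)/2$ for all $y\ge y_0$, with a suitable $y_0>0$. Induction over the intervals $[\exp_ny_0,\exp_{n+1}y_0]$ shows that $U$ is bounded on $[y_0,+\infty)$. The display now gives the first limit. The others follow from the case $k=1$ by integration.
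\end{proof}

\noindent
Thus $\gamma(x)\to0$ and $A(x)/x\to0$. Since $A(x)=A(\log_nx)+n$ eventually, $A$ tends to $+\infty$ more slowly than every $\log_n$.

\begin{lemma}\label{lem:left}
For real $\rho$ and $t\ge0$, the restrictions of $\gamma$ and $\exp_t$ to $(-\infty,\rho)$ are definable in $\cR$.
\end{lemma}
\begin{proof}
We have $\gamma(x)=e^x\gamma(e^x)$ and $\exp_t(x)=\log\exp_t(e^x)$, and $\gamma$, $\exp_t$ are analytic on a neighborhood of $[0,e^\rho]$.
\end{proof}

\subsection*{Towers}
For large $\xi,\eta$, write $\xi\approx\eta$ if $\log_m\xi\asymp\log_n\eta$ for some $m$, $n$. In that case
\begin{equation}\label{eq:close}
\log_{m+j}\xi-\log_{n+j}\eta\ \prec\ 1\qquad\text{for all }j\ge2.
\end{equation}
So $\approx$ is an equivalence relation, and we call its classes {\bf towers}. Let $\approx_G$ be the equivalence relation on the large elements generated by $\approx$ and the pairs $(\xi,\exp_t\xi)$ with $t\in G$, $t>0$. Its classes are the {\bf $G$-towers}. The $\Z$-towers are just the towers.

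\begin{lemma}\label{lem:towers}
\textup{(i)} If $\xi\approx_G\eta$, then $A(\eta)-A(\xi)-t\prec1$ for some $t\in G$, and so $\eta\le\exp_n\xi$ for some $n$.

\textup{(ii)} Let $\xi_1,\dots,\xi_u$ lie in distinct towers and put $\ell_{\nu j}:=\log_j\xi_\nu$. If $(\nu,j)\ne(\nu',j')$, then one of $\ell_{\nu j}$, $\ell_{\nu'j'}$ is $\prec$ the square root of the other.
\end{lemma}
\begin{proof}
It is enough to check the first part of (i) on the generating pairs. For $\xi\approx\eta$ use \eqref{eq:close} and the Mean Value Theorem. For (ii), note that $\log\ell_{\nu j}\not\asymp\log\ell_{\nu'j'}$.
\end{proof}

\section{Approximate Jets}\label{sec:jets}

\noindent
{\it In this section $\xi$ is large and $F\supseteq\R$ is a real closed subfield of $\R^*$.} An {\bf approximate $N$-jet at $\xi$}, for $N\in\N$, is a tuple $(g_0,\dots,g_{N-1})$ in $\R^*$ with
$$g_k-\gamma^{(k)}(\xi)\ \preceq\ \gamma(\xi)\,\xi^{-k-1}\qquad(k<N).$$
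By Lemma~\ref{lem:est} we then have $\xi^kg_k/\gamma(\xi)-(-1)^kk!\prec1$, and if $N\ge1$, then
\begin{equation}\label{eq:g0}
g_0>0,\qquad\log g_0\asymp\log\xi.
\end{equation}
We first merge exact jets at nearby points into one long approximate jet.

\begin{lemma}\label{lem:hermite}
Let $\xi=\eta_1,\eta_2,\dots,\eta_p$ be distinct elements of $F$ with $|\eta_i-\xi|\le1$, and let $K\ge1$. Suppose $F$ contains $A(\eta_i)-A(\xi)$ and $\gamma^{(k)}(\eta_i)$ for all $i$ and all $k<K$. Then $F$ contains an approximate $N$-jet at $\xi$, where $N:=p(K+1)-1$.
\end{lemma}
\begin{proof}
Hermite interpolation gives $Q\in F[X]$ of degree $\le N$ such that the function $h:=A-A(\xi)-Q$ has a zero of multiplicity $\ge K+1$ at each $\eta_i$. By Rolle's Theorem, each $h^{(j)}$ with $j\le N$ has a zero in $I:=[\xi-1,\xi+1]$. Hence $\max_I|h^{(j)}|\le2\max_I|h^{(j+1)}|$ for $j\le N$. Moreover $h^{(N+1)}=\gamma^{(N)}$, and $\max_I|\gamma^{(N)}|\preceq\gamma(\xi)\xi^{-N}$ by Lemma~\ref{lem:est}. So for $k<N$,
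$$\gamma^{(k)}(\xi)-Q^{(k+1)}(\xi)\ =\ h^{(k+1)}(\xi)\ \preceq\ \gamma(\xi)\xi^{-N}\ \preceq\ \gamma(\xi)\xi^{-k-1}.$$
Take $g_k:=Q^{(k+1)}(\xi)$.
\end{proof}

\noindent
Next we move an approximate jet from $\xi$ to $\log\xi$. This costs nothing if $F$ contains a good approximation to $\xi$, and otherwise it costs one entry. We do not assume that $\xi$ or $\log\xi$ lies in $F$.

\begin{lemma}\label{lem:descent}
Suppose $F$ contains an approximate $N$-jet at $\xi$, with $N\ge1$.
\begin{enumerate}
\item[\textup{(i)}] If $\tilde\xi-\xi\preceq\xi^{1/2}$ for some $\tilde\xi\in F$, then $F$ contains an approximate $N$-jet at $\log\xi$.
\item[\textup{(ii)}] In any case, $F$ contains an approximate $(N-1)$-jet at $\log\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(g_k)$ be the given jet and $\eta:=\log\xi$. For $i<N$ set
$$B_i(X):=\sum_{k\le i}\sigma_{ik}\,g_kX^{k+1}\in F[X],\qquad P_i(T):=B_i(\xi T)/\gamma(\eta)\in\R^*[T].$$
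Since $\gamma(\eta)=\xi\gamma(\xi)$, the coefficients of $P_i$ are infinitesimally close to those of $b_i$. By \eqref{eq:down},
\begin{equation}\label{eq:P1}
P_i(1)-\gamma^{(i)}(\eta)/\gamma(\eta)\ \preceq\ 1/\xi.
\end{equation}
Suppose $M\le N$ and $z\in F$ satisfy $z/\xi-1\preceq\eta^{-M}$. Then $P_i(z/\xi)-P_i(1)\preceq\eta^{-M}$, so $B_i(z)-\gamma^{(i)}(\eta)\preceq\gamma(\eta)\eta^{-M}$. Thus $(B_i(z))_{i<M}$ is an approximate $M$-jet at $\eta$ in $F$. Taking $M:=N$ and $z:=\tilde\xi$ gives (i).

For (ii) we may assume $M:=N-1\ge1$. Then $P_M(1)\preceq\eta^{-M}$ by \eqref{eq:P1} and Lemma~\ref{lem:est}, and $P_M'(1)\asymp1$ by \eqref{eq:simple}. So for a sufficiently big real $C$, the polynomial $P_M$ has opposite signs at $1\pm C\eta^{-M}$, and hence a zero $\tau$ between these points. Now $z:=\xi\tau$ is a zero of the nonzero polynomial $B_M\in F[X]$. As $F$ is real closed, $z\in F$, and the previous paragraph applies.
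\end{proof}

\section{A Lower Bound on Ranks}\label{sec:rank}

\noindent
{\it In this section $E$ is an $\cR$-subfield of finite rank.} The next result is the core of the paper.

\begin{prop}\label{prop:rank}
Let $\xi_1,\dots,\xi_u\in E$ be large and lie in distinct towers. Suppose $E$ contains an approximate $N_\nu$-jet at $\xi_\nu$ for $\nu=1,\dots,u$, where $N_\nu\in\N$. Then
$$\rk E\ \ge\ \sum_{\nu}(N_\nu+1).$$
\end{prop}
\begin{proof}
Let $d:=\rk E$, and let $F_0$ be the $\Ran$-subfield generated by a basis of $E$. Given $y_1,\dots,y_s\in E$, let $F_i$ be the $\Ran$-subfield generated by $F_{i-1}$, $y_i$, and $e^{y_i}$. Call $y_1,\dots,y_s$ a {\em chain\/} if for each $i$ exactly one of $y_i$, $e^{y_i}$ lies in $F_{i-1}$. Then $\rkan F_s\le d+s$.

Given a chain and $z\in F_s$, we can append at most one term so that the last field contains $e^z$; likewise for $\log z$ if $z>0$. So by (F1), each finite subset of $E$ lies in the last field of some chain.

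\claim{1}{No nontrivial $\Q$-linear combination of the terms of a chain is finite.}

\noindent
Suppose $y=q_1y_1+\dots+q_iy_i$ is finite, with $q_i\ne0$. Then $y$ and $e^y$ generate the same $\Ran$-subfield. Hence
$$y_i\in F_{i-1}\ \Leftrightarrow\ y\in F_{i-1}\ \Leftrightarrow\ e^y\in F_{i-1}\ \Leftrightarrow\ e^{y_i}\in F_{i-1},$$
contrary to the definition of a chain. This proves Claim~1.

\medskip\noindent
Take a chain whose last field contains the $\xi_\nu$ and the given jets, and let $Y$ be the $\Q$-linear span of its terms. Put $\ell_{\nu j}:=\log_j\xi_\nu$, and let $\Lambda$ be the $\Q$-linear span of all $\ell_{\nu j}$. For fixed $\nu$, the subspaces
$$Y_{\nu j}\ :=\ \{y\in Y:\ y-l\prec\ell_{\nu j}\text{ for some }l\in\Lambda\}$$
of the finite-dimensional space $Y$ decrease with $j$. Fix $n$ such that $Y_{\nu j}=Y_{\nu n}$ for all $\nu$ and all $j\ge n$.

By appending some of the $\ell_{\nu j}$ with $1\le j\le n$ we obtain a chain $y_1,\dots,y_s$ whose last field $F$ contains all $\ell_{\nu j}$ with $j\le n$. Let $Y'$ be the $\Q$-linear span of $y_1,\dots,y_s$. Then $Y'\subseteq Y+\Lambda$, and $y,e^y\in F$ for all $y\in Y'$. Set
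\begin{align*}
P_\nu\ &:=\ \{j>n:\ \ell_{\nu j}\asymp y\text{ for some }y\in Y'\},\\
S_\nu\ &:=\ \{j>n:\ \ell_{\nu j}\asymp\log z\text{ for some }z\in F^{>}\}.
\end{align*}
Then $P_\nu\subseteq S_\nu$, and $P_\nu$ is finite because $Y'$ is finite-dimensional.

\claim{2}{If $j\in P_\nu$, then $z-\ell_{\nu j}\preceq\ell_{\nu j}^{1/2}$ for some $z\in F$.}

\noindent
Take $y\in Y'$ with $y\asymp\ell_{\nu j}$, and write $y=y_0+l_0$ with $y_0\in Y$, $l_0\in\Lambda$. From $y\prec\ell_{\nu n}$ we get $y_0\in Y_{\nu n}=Y_{\nu,j+1}$. So there is $l\in\Lambda$ with $y-l\prec\ell_{\nu,j+1}$, and then $l\asymp\ell_{\nu j}$. By Lemma~\ref{lem:towers}(ii) we have $l-q\ell_{\nu j}\prec\ell_{\nu j}^{1/2}$ for some $q\in\Q^\times$. Thus $z:=y/q$ is as claimed.

\claim{3}{$|S_\nu\setminus P_\nu|\ge N_\nu+1$.}

\noindent
Since $\ell_{\nu0},\dots,\ell_{\nu n}\in F$, Lemma~\ref{lem:descent}(i) yields an approximate $N_\nu$-jet at $\ell_{\nu,n+1}$ in $F$. Starting at $j=n+1$, we move this jet from $\ell_{\nu j}$ to $\ell_{\nu,j+1}$ for as long as its length is positive:
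\begin{itemize}
\item if $j\in P_\nu$, then we keep its length, by Claim~2 and Lemma~\ref{lem:descent}(i);
\item if $j\notin P_\nu$, then we shorten it by one, using Lemma~\ref{lem:descent}(ii).
\end{itemize}
As $P_\nu$ is finite, the process stops. Let $Q_\nu$ be the set of $j$ at which the second alternative occurred, so $|Q_\nu|=N_\nu$.

The sets $\{n\}$, $P_\nu$, $Q_\nu$ are disjoint, and $j+1\in S_\nu$ for each $j$ in their union. For $j=n$ this is because $\ell_{\nu n}\in F$. For $j\in P_\nu$ it follows from Claim~2, and for $j\in Q_\nu$ from \eqref{eq:g0}. Hence $|S_\nu|\ge1+|P_\nu|+N_\nu$, which gives Claim~3.

\medskip\noindent
For each $\nu$ and $j\in S_\nu\setminus P_\nu$, pick $z_{\nu j}\in F^{>}$ with $\log z_{\nu j}\asymp\ell_{\nu j}$. We show that the $v(z_{\nu j})$ together with the $v(e^{y_i})$ are $\Q$-linearly independent. A linear relation between them makes a sum
$$\sum q_{\nu j}\log z_{\nu j}+\sum q_iy_i$$
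finite. If some $q_{\nu j}\ne0$, then by Lemma~\ref{lem:towers}(ii) the first sum is $\asymp\ell_{\nu j}$ for a pair $(\nu,j)$ with $j\in S_\nu\setminus P_\nu$. Then so is the second sum, contradicting $j\notin P_\nu$. Hence all $q_{\nu j}=0$, and then all $q_i=0$ by Claim~1. Now Claim~3 and (F2) give
\[s+\sum_\nu(N_\nu+1)\ \le\ \dim_\Q v(F^\times)\ \le\ \rkan F\ \le\ d+s.\qedhere\]
\end{proof}

\begin{cor}\label{cor:rank}
Let $K\ge1$, and let $\eta_1,\dots,\eta_m\in E$ be large, with $A(\eta_i)-A(\eta_j)\notin\Z$ for $i\ne j$. Suppose $E$ contains all $\gamma^{(k)}(\eta_i)$ with $k<K$, and contains $A(\eta_i)-A(\eta_j)$ whenever $\eta_i\approx\eta_j$. If $E$ meets $q$ towers that contain no $\eta_i$, then
$$\rk E\ \ge\ m(K+1)+q.$$
\end{cor}
\begin{proof}
By \eqref{eq:down}, the hypotheses are preserved when one $\eta_i$ is replaced by $\log\eta_i$. So by \eqref{eq:close} we may assume $|\eta_i-\eta_j|\le1$ whenever $\eta_i\approx\eta_j$. If a tower contains exactly $p\ge1$ of the $\eta_i$, then Lemma~\ref{lem:hermite} gives an approximate $(p(K+1)-1)$-jet in $E$ at one of them. In each of the $q$ other towers take an element of $E$, with the empty jet. Now apply Proposition~\ref{prop:rank}.
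\end{proof}

\section{Regular Zeros}\label{sec:zeros}

\noindent
Let $\Phi:=\{\gamma\}\cup\{\exp_t:t\in G,\ t>0\}$. Let $\cF_n$ be the $\R$-algebra of functions $\R^n\to\R$ generated by the $\cR$-definable $C^\infty$-functions and the functions $\phi^{(k)}\circ L$, with $\phi\in\Phi$ and $L\colon\R^n\to\R$ affine. These algebras contain the polynomials and are stable under partial differentiation and affine substitutions.

The functions in $\bigcup_n\cF_n$ generate the same definable sets as $\cS_G$. Indeed, a function analytic near a closed box becomes an element of $\cF_n$ after composition with a semialgebraic analytic diffeomorphism from $\R^n$ onto a slightly larger open box.

Let $f=(f_1,\dots,f_n)$ with $f_i\in\cF_{r+n}$, and let $c$ be an $r$-tuple. A {\bf regular zero} of $f(c,-)$ is an $n$-tuple $a$ with $f(c,a)=0$ and $\det(\partial f/\partial x)(c,a)\ne0$, where $x$ denotes the last $n$ variables.

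\subsection*{Counting towers}
We bound ranks from above by means of derivations, in the usual way; cf.~\cite{FK}. Let $E$ be an $\cR$-subfield of finite rank. Let $\operatorname{Der}(E)$ be the $\R^*$-linear space of maps $\delta\colon E\to\R^*$ such that
$$\delta\big(h(y)\big)\ =\ \sum_i\partial_ih(y)\,\delta y_i$$
for every $\cR$-definable $C^1$-function $h$ with open domain and every tuple $y$ from $E$ in that domain. Such a $\delta$ vanishes on $\R$.

If $e$ is a basis of $E$, then each element of $E$ has the form $h(e)$ for such an $h$. Two choices of $h$ agree on a definable open set containing $e$. So $\delta$ is determined by its values on $e$, and these can be prescribed freely. Thus $\dim\operatorname{Der}(E)=\rk E$.

\begin{prop}\label{prop:zeros}
Let $c\in(\R^*)^r$, and let $a\in(\R^*)^n$ be a regular zero of $f(c,-)$. Then the $\cR$-subfield generated by $c,a$ meets at most $r$ $G$-towers.
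\end{prop}
\begin{proof}
The $f_i$ are polynomials in $\cR$-definable $C^\infty$-functions and finitely many functions $\phi^{(k)}\circ L$. Take $K\ge1$ greater than all $k$ that occur. Let $B$ be the finite set consisting of the large values $b=L(c,a)$ for the $L$ that occur, together with the $\exp_tb$ for these $b$ and the $\exp_t$ that occur.

Choose $\eta_1,\dots,\eta_m\in B$ such that $A(\eta_i)-A(\eta_j)\notin\Z$ for $i\ne j$, and each element of $B$ is $\exp_l\eta_i$ for some $i$ and some $l\in\N$. Let $u$ be the number of $G$-towers that contain some $\eta_i$. Let $E$ be the $\cR$-subfield generated by $c$, $a$, the $\eta_i$, the $\gamma^{(k)}(\eta_i)$ with $k<K$, and the
$$D_{ij}\ :=\ A(\eta_i)-A(\eta_j)\qquad(\eta_i\approx_G\eta_j).$$
Consider the following linear conditions on $\delta\in\operatorname{Der}(E)$:
\begin{enumerate}
\item $\delta c_1=\dots=\delta c_r=0$;
\item $\delta\big(\gamma^{(k)}(\eta_i)\big)=\gamma^{(k+1)}(\eta_i)\,\delta\eta_i$ for all $i$ and all $k<K$;
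\item $\delta D_{ij}=\gamma(\eta_i)\,\delta\eta_i-\gamma(\eta_j)\,\delta\eta_j$ whenever $\eta_i\approx_G\eta_j$.
\end{enumerate}
In (3) it suffices to use one fixed $\eta_j$ from each $G$-tower. So these amount to at most $r+mK+(m-u)$ conditions. We show that they force $\delta=0$.

Say that $\delta$ {\em respects\/} a function $\phi$ at $b\in E$ if $\phi(b)\in E$ and $\delta(\phi(b))=\phi'(b)\,\delta b$. By the Chain Rule, this property is preserved under composition and under substitution into $\cR$-definable $C^1$-functions. By (2) and \eqref{eq:up}, $\delta$ respects $\gamma,\dots,\gamma^{(K-1)}$ at each $b\in B$. Since $e^x\gamma(e^x)=\gamma(x)$, we also have $\gamma(b)\,\delta b=\gamma(\eta_i)\,\delta\eta_i$ for $b=\exp_l\eta_i$.

Let $b$ and $b'=\exp_tb$ lie in $B$, with $t\in G$, $t>0$. Say $b$, $b'$ are iterated exponentials of $\eta_j$, $\eta_i$, respectively. Then $\eta_i\approx_G\eta_j$ and $D_{ij}\in\R$, so (3) gives $\gamma(b')\,\delta b'=\gamma(b)\,\delta b$. In view of
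$$\exp_t'\ =\ \gamma/(\gamma\circ\exp_t),$$
this says that $\delta$ respects $\exp_t$ at $b$. Differentiating this identity shows that $\delta$ then respects $\exp_t^{(k)}$ at $b$ for all $k<K$. If $b=L(c,a)$ is not large, then $\delta$ respects all $\phi^{(k)}$ with $\phi\in\Phi$ at $b$, by Lemma~\ref{lem:left}.

Hence the Chain Rule applies to $f_i(c,a)=0$, and by (1) it gives
$$\sum_j\frac{\partial f_i}{\partial x_j}(c,a)\,\delta a_j\ =\ 0\qquad(i=1,\dots,n).$$
Since $a$ is a regular zero, all $\delta a_j=0$. So $\delta$ vanishes at each $L(c,a)$, hence on $B$, hence by (2) and (3) on all generators of $E$. These include a basis of $E$, so $\delta=0$. Therefore
$$\rk E\ \le\ r+m(K+1)-u.$$
If $E$ meets $q$ $G$-towers that contain no $\eta_i$, then Corollary~\ref{cor:rank} gives $\rk E\ge m(K+1)+q$. Thus $u+q\le r$.
\end{proof}

\begin{cor}\label{cor:finite}
If $f_1,\dots,f_n\in\cF_n$, then $(f_1,\dots,f_n)$ has only finitely many regular zeros in $\R^n$.
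\end{cor}
\begin{proof}
Otherwise saturation gives a regular zero $a\in(\R^*)^n\setminus\R^n$. The field $\R(a)$ then has large elements, contradicting Proposition~\ref{prop:zeros} for $r=0$.
\end{proof}

\subsection*{O-minimality}
Write $Z(f)$ for the zero set of a function $f$. We use Wilkie's Theorem of the Complement in the following form. It is \cite[Theorem~1.8]{W99}, applied to the weak structure that consists of the projections of zero sets.

\begin{theorem}[Wilkie]\label{thm:wilkie}
For each $n$, let an $\R$-algebra of $C^\infty$-functions $\R^n\to\R$ be given that contains the polynomials. Assume these algebras are stable under affine substitutions. Assume also that for each $f$ in one of them, and each splitting $(c,x)$ of its variables, the number of connected components of $Z(f(c,-))$ is bounded independently of $c$. Then the expansion of the real field by these functions is o-minimal. Each of its definable sets is obtained from sets $Z(f)$ by finitely many unions, intersections, coordinate projections, and topological closures.
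\end{theorem}

\noindent
By a theorem of Lion \cite{Lion}, the finiteness in Corollary~\ref{cor:finite} implies the required uniform bound. We prove the version we need as Proposition~\ref{prop:lion} in the appendix. So Theorem~\ref{thm:wilkie} applies to the $\cF_n$, and we obtain:

\begin{cor}\label{cor:omin}
The structure $\cS_G$ is o-minimal.
\end{cor}

\section{Proofs of Theorems A and B}\label{sec:proofs}

\noindent
We first extend the count of towers from regular zeros to all definable sets. As in \cite{W99}, closures are handled by extra parameters of very different sizes. Then we deduce the two theorems and a consequence for Hardy fields.

\subsection*{Towers in definable sets}
Let $\cX_0$ be the collection of coordinate projections of the sets $Z(f)$ with $f\in\bigcup_n\cF_n$. It contains all semialgebraic sets. Let $\cX_{k+1}$ be the collection of coordinate projections of the sets $\overline{X_1}\cap\dots\cap\overline{X_p}$ with $X_1,\dots,X_p\in\cX_k$.

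An induction on $k$ shows that $\cX_k\subseteq\cX_{k+1}$, and that $\cX_k$ is stable under products with $\R$, permutations of coordinates, finite intersections, finite unions, and projections. (For unions, use $\bigcap_i\overline{X_i}\cup\bigcap_j\overline{X_j'}=\bigcap_{i,j}\overline{X_i\cup X_j'}$.) So by Theorem~\ref{thm:wilkie}, every set definable in $\cS_G$ lies in some $\cX_k$.

For a tuple $c$ in $\R^*$, let $\dcl(c)$ be the definable closure of $\R$ and $c$ with respect to $\cS_G$. By Corollary~\ref{cor:omin} it is an elementary $\cS_G$-substructure of $\R^*$. For a tuple $b$ in $\R^*$, let $\tw_c(b)$ be the number of $G$-towers that contain some $|b_i|$ which is large and lies in the convex hull of $\dcl(c)$.

Call a tuple $w=(w_1,\dots,w_e)$ {\bf steep over $c$} if $w_i>\dcl(c,w_1,\dots,w_{i-1})$ for all $i$. Steep tuples of any length exist by saturation. By Lemma~\ref{lem:towers}(i), the $w_i$ lie in distinct $G$-towers, none of which meets the convex hull of $\dcl(c)$. Hence for such $w$, and tuples $a$, $a'$ with Euclidean distance $|a-a'|\le1$,
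\begin{equation}\label{eq:steep}
\tw_c(c,a)\ \le\ \tw_{(c,w)}(c,w,a')-e.
\end{equation}

\begin{prop}\label{prop:definable}
Let $X\subseteq\R^{r+n}$ be definable in $\cS_G$ and $c\in(\R^*)^r$. If the fiber $X_c\subseteq(\R^*)^n$ is nonempty, then $\tw_c(c,a)\le r$ for some $a\in X_c$.
\end{prop}
\begin{proof}
We treat $X\in\cX_k$ by induction on $k$, for all $r$, $n$, $c$ at once. Omitting coordinates of $a$ does not increase $\tw_c(c,a)$. So we may assume $X=Z(f)$ with $f\in\cF_{r+n}$ if $k=0$, and $X=\overline{X_1}\cap\dots\cap\overline{X_p}$ with all $X_j\in\cX_{k-1}$ if $k\ge1$. Take $z\in X_c$ with coordinates in $\dcl(c)$.

\medskip\noindent
{\it Case $k=0$.} Take $w=(w_0,\dots,w_n)$ steep over $c$, and put $y:=(1/w_1,\dots,1/w_n)$. The function
$$x\ \mapsto\ |x-y|^2+w_0f(c,x)^2$$
attains a minimum on $(\R^*)^n$, say at $a'$. Comparing with its value at $z$ gives $|a'|\le|z|+2$ and $f(c,a')^2\le(|z|+1)^2/w_0$. On the closed and bounded set
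$$\big\{x:\ |x|\le|z|+2,\ \dist(x,X_c)\ge1\big\},$$
the function $f(c,-)^2$ is bounded below by a positive element of $\dcl(c)$. So $a'$ is not in this set, and we have $a\in X_c$ with $|a-a'|\le1$.

As $a'$ is a critical point, the map $x\mapsto x+w_0f(c,x)\nabla_xf(c,x)$ sends $a'$ to $y$. The set of critical values of this map is definable over $(c,w_0)$, and has empty interior by Sard's Theorem. The coordinates of $y$ are $\dcl$-independent over $(c,w_0)$, so $y$ is not a critical value. Thus $a'$ is a regular zero of the system
$$w_i\Big(x_i+w_0f(c,x)\frac{\partial f}{\partial x_i}(c,x)\Big)-1\qquad(i=1,\dots,n),$$
which has the $r+n+1$ parameters $c,w$. Proposition~\ref{prop:zeros} yields $\tw_{(c,w)}(c,w,a')\le r+n+1$, and so $\tw_c(c,a)\le r$ by \eqref{eq:steep}.

\medskip\noindent
{\it Case $k\ge1$.} Let $Y\subseteq\R^{r+2+n}$ consist of the $(c',s_1,s_2,x)$ such that $|x|\le s_1$, $s_2>0$, and each $X_j$ has a point at distance $<1/s_2$ from $(c',x)$. Then $Y\in\cX_{k-1}$. Take $w=(w_1,w_2)$ steep over $c$. Then $z\in Y_{(c,w)}$, so the inductive hypothesis gives $a'\in Y_{(c,w)}$ with $\tw_{(c,w)}(c,w,a')\le r+2$. On the closed and bounded set
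$$\big\{x:\ |x|\le w_1,\ \dist(x,X_c)\ge1\big\},$$
the continuous function $x\mapsto\max_j\dist\big((c,x),X_j\big)$ is positive. So it is bounded below there by a positive element of $\dcl(c,w_1)$, which exceeds $1/w_2$. Hence we have $a\in X_c$ with $|a-a'|\le1$, and \eqref{eq:steep} gives $\tw_c(c,a)\le r$.
\end{proof}

\begin{cor}\label{cor:onetower}
If $f\colon\R\to\R$ is definable in $\cS_G$ and tends to $+\infty$, then $f(\xi)\approx_G\xi$ for every large $\xi$.
\end{cor}
\begin{proof}
Apply Proposition~\ref{prop:definable} to the graph of $f$, with $r=1$ and $c=\xi$. Both $\xi$ and $f(\xi)$ are large and lie in $\dcl(\xi)$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmB}}
O-minimality is Corollary~\ref{cor:omin}. Let $f$ be as in the theorem. The function $A\circ f-A$ is definable in the o-minimal structure $\cP(\cS_G)$, so it has a limit in $\R\cup\{\pm\infty\}$ at $+\infty$. By Corollary~\ref{cor:onetower} and Lemma~\ref{lem:towers}(i), its value at a large $\xi$ is infinitesimally close to some $t\in G$. Hence the limit is $t$. \qed

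\medskip\noindent
In this situation $f<\exp_n$ eventually for any $n>t$, so $\cS_G$ is exponentially bounded. If $\log_mf(x)/\log_nx\to1$, then $t=m-n\in\Z$ by \eqref{eq:close}. So for positive $t\in G\setminus\Z$, the function $\exp_t$ shows that $\cS_G$ is not levelled.

\subsection*{Proof of Theorem~\ref{thmA}}
The structure $(\cR,\gamma)$ has the same definable sets as $\cS_\Z$, so it is o-minimal. Let $f$ be definable in it and tend to $+\infty$, and let $\xi$ be large. Corollary~\ref{cor:onetower} gives $m$, $n$ with $\log_mf(\xi)\asymp\log_n\xi$. Then $\log_{m+1}f(\xi)/\log_{n+1}\xi$ is infinitesimally close to $1$. By o-minimality, $\log_{m+1}f(x)/\log_{n+1}x\to1$. Thus $(\cR,\gamma)$ is levelled.

We saw after Lemma~\ref{lem:est} that the antiderivative $A$ of $\gamma$ tends to $+\infty$ more slowly than every $\log_n$. The Pfaffian closure defines $A$, and hence its compositional inverse, which eventually exceeds every $\exp_n$. \qed

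\subsection*{A gap in an o-minimal Hardy field}
Let $H$ be the Hardy field of germs at $+\infty$ of the functions definable in $(\cR,\gamma)$. Here $\prec$, $\asymp$, $\sim$ denote the usual asymptotic relations in $H$ and in $\T$. For background on $\T$, see \cite[Appendix~A]{ADH}.

\begin{cor}\label{cor:gap}
No $g\in H$ satisfies $g'\sim\gamma$, so $(\cR,\gamma)$ is not closed under asymptotic integration. Moreover, there is no embedding $H\to\T$ of ordered differential fields.
\end{cor}
\begin{proof}
If $g'\sim\gamma$, then $g\sim A$ by l'H\^opital's Rule, which is impossible in a levelled structure.

Next put $\ell_n:=\log_nx$. Then $\gamma=\ell_n'\cdot(\gamma\circ\ell_n)$, so Lemma~\ref{lem:est} gives $(1/\ell_n)'\prec\gamma\prec\ell_n'$ for all $n$. An embedding $H\to\T$ is the identity on $\R$ and sends $x$ to $x+c$ for some $c\in\R$. By induction it sends $\ell_n$ to an element asymptotic to the $n$th iterated logarithm of $x$ in $\T$, also denoted by $\ell_n$. The image of $\gamma$ has an antiderivative $z\in\T$ with $z\not\asymp1$, and then $1/\ell_n\prec z\prec\ell_n$ for all $n$. This contradicts the coinitiality of $(\ell_n)$ among the positive infinite elements of $\T$.
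\end{proof}

\section{Some Open Questions}

\noindent
Theorem~\ref{thmA} shows that a bound on growth in $\cS$ does not by itself control growth in $\cP(\cS)$. We do not know the right additional hypothesis. The first question proposes one; see \cite[Section~11.7]{ADH} for $\omega$-freeness.
\begin{enumerate}
\item Let $\cS$ be a levelled o-minimal expansion of the real exponential field whose Hardy field is $\omega$-free. Is $\cP(\cS)$ exponentially bounded?
\item Is $\cS_G$ model complete when the derivatives of the functions in $\Phi$ are added to the language?
\end{enumerate}

\appendix
\section{Uniform Finiteness}

\noindent
We prove here the version of Lion's theorem \cite{Lion} used in Section~\ref{sec:zeros}. The argument follows Khovanskii's method \cite{Kh}. It uses only Corollary~\ref{cor:finite} and the stability properties of the algebras $\cF_n$. All points and parameters in this appendix are real.

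\begin{lemma}\label{lem:uniform}
Let $f=(f_1,\dots,f_n)$ with $f_i\in\cF_{r+n}$. Then the number of regular zeros of $f(c,-)$ is bounded independently of $c\in\R^r$.
\end{lemma}
\begin{proof}
We use induction on $r$, for all $n$. The case $r=0$ is Corollary~\ref{cor:finite}. Let $r\ge1$, write $c=(c',s)$, and put $J:=\det(\partial f/\partial x)$. With a new variable $y$, set $g:=(f,\,yJ-1)$ and
$$\Gamma_{c'}\ :=\ \big\{z=(s,x,y)\in\R^{n+2}:\ g(c',z)=0\big\}.$$
On $\Gamma_{c'}$ we have $\det\big(\partial g/\partial(x,y)\big)=J^2\ne0$. So $\Gamma_{c'}$ is a smooth curve, closed in $\R^{n+2}$, on which $s$ is a local coordinate everywhere. Hence $s$ is injective on each connected component. The number of regular zeros of $f(c',s,-)$ is therefore at most the number of components of $\Gamma_{c'}$.

For $p\in\R^{n+2}$, the function $|z-p|^2$ attains a minimum on each component. Let $h_p(c',z)$ be the determinant whose rows are the $z$-gradients of the entries of $g$ and the vector $z-p$. The critical points of $|z-p|^2$ on $\Gamma_{c'}$ are the zeros of $(g,h_p)(c',-)$, and the nondegenerate ones are its regular zeros.

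For each $c'$ and almost all $p$, all these critical points are nondegenerate \cite[Theorem~6.6]{Mil}. The set of exceptional pairs $(c',p)$ is $\sigma$-compact. So Fubini's Theorem gives one $p$ that works for almost all $c'$. The inductive hypothesis applied to $(g,h_p)$ then yields $N$ such that $f(c',s,-)$ has at most $N$ regular zeros, for almost all $c'$ and all $s$. By the Implicit Function Theorem, having more than $N$ regular zeros is an open condition on $c$. So the bound holds for all $c$.
\end{proof}

\begin{prop}\label{prop:lion}
Let $f\in\cF_{r+n}$. Then the number of connected components of $Z(f(c,-))$ is bounded independently of $c\in\R^r$.
\end{prop}
\begin{proof}
For $z=(x,y)\in\R^{n+1}$ put $h(c,\rho,z):=f(c,x)^2+(|z|^2-\rho^2)^2$. Suppose $Z(f(c,-))$ has at least $N\ge1$ components, and take $\rho>0$ such that the ball $|x|\le\rho$ meets $N$ of them. Then the compact set $Z:=Z(h(c,\rho,-))$ has at least $N$ components. So it is a disjoint union of $N$ nonempty compact sets. Enclose these in disjoint bounded open sets $U_1,\dots,U_N$.

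The function $h(c,\rho,-)\ge0$ has a zero in each $U_i$ and is positive on the boundary of $U_i$. So for all sufficiently small $p\in\R^{n+1}$, the function $h(c,\rho,z)-p\cdot z$ has a local minimum in each $U_i$. By Sard's Theorem we can take such a $p$ to be a regular value of $\nabla_zh(c,\rho,-)$. Then the system $\nabla_zh(c,\rho,z)-p$, with parameters $c,\rho,p$, has at least $N$ regular zeros. Lemma~\ref{lem:uniform} now bounds $N$.
\end{proof}

\end{document}
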